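\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\hh}{\hat h}
\newcommand{\bfa}{{\mathbf a}}
\newcommand{\bfj}{{\mathbf j}}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}

\keywords{Multiplicative dependence, abelian variety, elliptic divisibility sequence, greatest common divisor}
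\subjclass[2020]{Primary: 11G10, 11J97. Secondary: 11G05, 11G50.}

\begin{document}
\title[Multiplicative dependence on abelian varieties]{Multiplicative dependence at rational points of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_s$ be rational functions on an abelian variety over a number field. We prove that all multiplicative relations among their values at rational points, however large the exponents, come from identities on finitely many translates of abelian subvarieties. We deduce this from a bound for greatest common divisors of powers whose exceptional set does not depend on the exponents. For products of elliptic curves, we obtain structure and finiteness theorems for the dependent tuples counted by B\'erczes, Bhakta, Hajdu, Ostafe, and Shparlinski. For instance, any $s$ rational points of large height on an elliptic curve over $\mathbb{Q}$ that are distinct up to sign and torsion have multiplicatively independent denominators and multiplicatively independent $x$-coordinates.
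\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We begin with the problem that motivates this paper and with its solution (Question~\ref{q:main} and Theorem~\ref{thm:relations}). The diophantine inequality behind it needs more notation and is stated in Section~\ref{sec:gcd}. The consequences for elliptic curves are stated and proved in Section~\ref{sec:further}.

Let $A$ be an abelian variety over a number field $K$, let $f_1,\ldots,f_s\in K(A)^*$, and let $\Gamma$ be a finitely generated subgroup of $K^*$. Let $U$ be the open set on which every $f_i$ is regular and non-zero. For $\bfa\in\Z^s$ write $f^{\bfa}=f_1^{a_1}\cdots f_s^{a_s}$. The relations satisfied at a point $P\in U(K)$ form the group
$$\Rel(P)=\{\bfa\in\Z^s:\ f^{\bfa}(P)\in\Gamma\}.$$
By a \emph{coset} we mean a translate, by a point of $A(K)$, of a possibly zero abelian subvariety defined over $K$. For a coset $T$ meeting $U$, put
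$$\Rel(T)=\{\bfa\in\Z^s:\ f^{\bfa}|_T\text{ is a constant belonging to }\Gamma\}.$$

When $\dim A=1$, these groups are well understood. Bombieri, Masser, and Zannier \cite{BMZ99} proved that functions on a curve that are multiplicatively independent modulo constants take dependent values only on a set of bounded height. Hence they do so at only finitely many rational points. In higher dimension a single relation defines a hypersurface, so there is no height bound. Habegger's extension \cite{Hab09} of their theorem requires as many independent relations as the dimension.

The difficulty is already present on the square of an elliptic curve. Faltings' theorem describes the rational points on each of the curves
\begin{equation}\label{eq:basic}
x(P)^a=x(Q)^b,
\end{equation}
but it says nothing about their union over all $(a,b)$. B\'erczes, Bhakta, Hajdu, Ostafe, and Shparlinski \cite{BBHOS25} study $s$-tuples of rational points on elliptic curves whose $x$-coordinates or denominators are multiplicatively dependent, and they give upper bounds for the frequency of such tuples; see also \cite{Bha26}. These counting results leave open the problem of describing the dependent tuples. We formulate it for arbitrary abelian varieties:

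\begin{question}\label{q:main}
Do finitely many cosets account for all multiplicative relations at all rational points?
\end{question}

We know of no earlier answer, even for \eqref{eq:basic}. For multiplicative groups, Bilu and Luca \cite{BL26} consider a parallel question about sums of two elements of finitely generated groups. They settle it for two sums, and for three sums under a weak form of the $abc$-conjecture. Our result is unconditional:

\begin{theorem}\label{thm:relations}
There is a finite set $\cT$ of cosets such that every $P\in U(K)$ lies on some $T\in\cT$ with $\Rel(P)=\Rel(T)$. In particular:
\begin{itemize}
\item[(i)] only finitely many subgroups of $\Z^s$ occur as $\Rel(P)$;
\item[(ii)] if $\Rel(A)=0$, then $\Rel(P)=0$ for every $P\in U(K)$ outside finitely many proper cosets.
\end{itemize}
\end{theorem}

Nothing of this kind holds on $\bP^2$, where the affine coordinates are dependent at the Zariski dense set of points $(t,t^a)$.

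There are two further applications. First, the minimally dependent tuples of \cite{BBHOS25} lie on finitely many cosets of dimension at most $s/2$, and there are only finitely many of them if the curves are pairwise non-isogenous (Theorem~\ref{thm:minimal}). Second, on a single curve, $s$ points of large height can be dependent only if two of them agree up to sign and torsion (Theorem~\ref{thm:one curve}). For denominators of multiples of one point, this follows from Silverman's primitive divisor theorem \cite{Sil88}. Our statement applies to the whole Mordell-Weil group.

Here is an outline of the proof. A relation such as \eqref{eq:basic} forces a power of one denominator to share a large factor with a power of another. If $b/a$ is large, then $Q$ has much smaller height than $P$, and the usual gcd inequalities give no information. We therefore prove a gcd inequality that is uniform in the exponents. Given a sequence of counterexamples, we split $A$ up to isogeny into factors on each of which the heights grow at a single rate. The slower factors are treated as coefficients of small height. We then apply the method of Vojta \cite{Voj91} and Faltings \cite{Fal91} to $m$ of the points, with a separate degree for each rate of growth. The conditions imposed on the auxiliary section have codimension two. As a result their cost has order $\sqrt m$, while the common factors give a gain of order $m$. The proof is ineffective.

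\section{Greatest common divisors with weights}\label{sec:gcd}

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, put $w_v=[K_v:\Q_v]/[K:\Q]$, and let $\C_v$ be the completion of an algebraic closure of $K_v$. We write $h$ for the absolute logarithmic height of a point of projective space, or of the coefficient vector of a non-zero polynomial. On an abelian variety, $\hh$ is the N\'eron-Tate height of an ample symmetric line bundle, and $|P|=\hh(P)^{1/2}$. Any two such heights are bounded by constant multiples of each other, so we name the line bundle only when it matters.

For a divisor $D$ on $A$, a Weil function is a family $\lambda_{D,v}=-w_v\log\|1_D\|_v$, where $1_D$ is the canonical rational section of $\mathcal O(D)$ and $(\|\cdot\|_v)_v$ is an adelic metric. Two choices differ by bounded functions that vanish for all but finitely many $v$; see \cite{BG06}. When $D$ is effective, we always choose $\lambda_{D,v}\geq 0$. For $P\in A(K)$ outside the support of $D$, put
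$$h_D(P)=\sum_v\lambda_{D,v}(P).$$

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $D$ and $D'$ be non-zero effective divisors on $A$ without a common component, and let $\epsilon>0$. There is a Zariski closed set $Z\subsetneq A$, containing their supports, such that
\begin{equation}\label{eq:main}
\sum_v\min\{a\lambda_{D,v}(P),\,b\lambda_{D',v}(P)\}\leq\epsilon\max\{a\,h_D(P),\,b\,h_{D'}(P)\}
\end{equation}
for every $P\in A(K)\setminus Z$ and all real numbers $a,b>0$.
\end{theorem}

\begin{example}\label{eg:denominator}
Let $E$ be an elliptic curve given by a Weierstrass equation over $\Z$. For $P\in E(\Q)\setminus\{O\}$, the denominator of $x(P)$ is the square of a positive integer $d_P$. The functions $\frac12\log\max\{1,|x|_v\}$ form a Weil function for $(O)$, whose value at a prime $p$ is $-\log|d_P|_p$. If $E'$ is a second such curve, Theorem~\ref{thm:main} gives
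$$\log\gcd(d_P^a,d_Q^b)\leq\epsilon\max\{a\hh(P),b\hh(Q)\}$$
for all positive integers $a,b$ and all rational points $(P,Q)$ outside one proper closed subset of $E\times E'$.
\end{example}

\begin{remark}
The maximum in \eqref{eq:main} cannot be replaced by the minimum. Indeed $d_Q$ divides $d_{nQ}$, and the points $(nQ,Q)$ are Zariski dense in $E^2$ when $E(\Q)$ is infinite.
\end{remark}

\begin{remark}
The case $a=b$ is the inequality that Silverman \cite{Sil05} derived from Vojta's conjecture for blowups. It was recently proved for abelian surfaces in \cite{Surf26}, and Gao \cite{Gao26} proved a function field version. Its analogue for tori is due to Bugeaud-Corvaja-Zannier \cite{BCZ03}, Corvaja-Zannier \cite{CZ05}, and Levin \cite{Lev19}. We do not use these results. The case $a=b$ yields \eqref{eq:main} only with a set $Z$ that depends on $a/b$. The independence of $Z$ from the weights is what Theorem~\ref{thm:relations} requires.
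\end{remark}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:relations}}\label{sec:proof}

We use the following three results from diophantine approximation.

\begin{theorem}[Faltings]\label{thm:Faltings}
Let $A$ be an abelian variety over $K$.
\begin{itemize}
\item[(i)] If $Z\subseteq A$ is closed, then $Z(K)$ is covered by finitely many cosets contained in $Z$ \cite{Fal94}.
\item[(ii)] If $D$ is an effective divisor, $v$ is a place, and $\epsilon>0$, then $\lambda_{D,v}(P)\leq\epsilon\hh(P)+O(1)$ for $P\in A(K)$ outside the support of $D$ \cite[Theorem~2]{Fal91}.
\end{itemize}
\end{theorem}

\begin{theorem}[Vojta's inequality, in the form of R\'emond \cite{Rem00}]\label{thm:Vojta}
Let $Y$ be an irreducible closed subvariety of positive dimension in an abelian variety over $\Qbar$. Let $Z_Y$ be the union of the translates of non-zero abelian subvarieties contained in $Y$. There is $c>1$ such that no points $y_0,\ldots,y_{\dim Y}\in(Y\setminus Z_Y)(\Qbar)$ satisfy $|y_0|\geq c$ together with
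$$|y_{i+1}|\geq c|y_i|\quad\text{and}\quad\langle y_i,y_{i+1}\rangle\geq(1-1/c)|y_i||y_{i+1}|\qquad(0\leq i<\dim Y).$$
\end{theorem}

By the theorems of Ueno and Kawamata \cite{Kaw80}, $Z_Y$ is a proper closed subset of $Y$ when $Y$ has finite stabilizer.

Let $\sigma$ be a non-zero section of a line bundle on a product of smooth varieties, and let $y=(y_k)$ be a point. Expand $\sigma$ in a local trivialization, using a system of local parameters $z_k$ at each $y_k$. The \emph{index} of $\sigma$ at $y$ with respect to positive numbers $(d_k)$ is the least value of $\sum_k|j_k|/d_k$ over the monomials $\prod_k z_k^{j_k}$ that occur. Here $|j_k|$ is the total degree of the multi-index $j_k$. The index does not depend on the trivialization or on the parameters.

\begin{theorem}[Product Theorem]\label{thm:product}
Let $N\geq2$, let $g_1,\ldots,g_N\geq1$, and let $\epsilon_0>0$. There is $c_0\geq1$ with the following property. Let $F\neq0$ be a multihomogeneous polynomial over $\Qbar$ on $\prod_k\bP^{g_k}$, of positive degrees $d_1,\ldots,d_N$ with $d_k\geq c_0d_{k+1}$. Suppose that $F$ has index at least $\epsilon_0$ at an algebraic point $(\xi_k)$ with respect to $(d_k)$. Then for some $k$ there is a form $G\neq0$ over $\Qbar$ on $\bP^{g_k}$ with
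$$G(\xi_k)=0,\qquad\deg G\leq c_0,\qquad d_kh(G)\leq c_0\bigl(h(F)+d_1+\cdots+d_N\bigr).$$
\end{theorem}

This is due to Faltings \cite[Section~3]{Fal91}; see the Corollary in Evertse \cite{Eve95} for explicit constants. These references place some $\xi_k$ on a proper subvariety of $\bP^{g_k}$ whose degree and height satisfy bounds of this shape. The form $G$ is obtained from the Chow form of that subvariety by a linear projection.

\begin{definition}
A sequence of points on an irreducible variety is \emph{generic} if every proper closed subset contains only finitely many of its terms. A sequence $(x_n)$ in $B(K)$, where $B$ is a non-zero abelian variety, is \emph{pure} if it is generic and
$$\liminf_{n\to\infty}\frac{\hh(x_n\bmod H)}{\hh(x_n)}>0$$
for every abelian subvariety $H\subsetneq B$ over $\Qbar$.
\end{definition}

Both properties pass to subsequences. Since there are only countably many closed subsets over $\Qbar$, every Zariski dense set contains a generic sequence. By Northcott's theorem, $\hh(x_n)\to\infty$ along a generic sequence in $B(K)$.

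\begin{lemma}\label{lem:stabilizer}
Let $D\neq0$ be an effective divisor on $A$, let $H$ be the identity component of its stabilizer, and let $(P_n)$ be generic in $A(K)$. Then, as $n\to\infty$,
$$h_D(P_n)\asymp\hh(P_n\bmod H)\to\infty\quad\text{and}\quad\lambda_{D,v}(P_n)=o(h_D(P_n))\ \text{ for each }v.$$
\end{lemma}
\begin{proof}
The divisor $D$ is the pullback of an effective divisor with finite stabilizer on $A/H\neq0$, and such a divisor is ample \cite[Section~6]{Mum70}. The image of $(P_n)$ in $A/H$ is generic. This gives the first assertion. Theorem~\ref{thm:Faltings}(ii), applied on $A/H$, gives the second.
\end{proof}

\begin{lemma}\label{lem:scales}
Suppose that $A\neq0$ and that all its abelian subvarieties are defined over $K$. Let $(P_n)$ be generic in $A(K)$. After passing to a subsequence, we can write
$$P_n=P^*+\phi(x_{1,n},\ldots,x_{r,n}),$$
where $P^*\in A(K)$, $\phi:B_1\times\cdots\times B_r\to A$ is an isogeny over $K$, each $(x_{j,n})_n$ is pure in $B_j(K)$, and $\hh(x_{j+1,n})=o(\hh(x_{j,n}))$ for $j<r$.
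\end{lemma}
\begin{proof}
Choose an abelian subvariety $B_1\subseteq A$ of least dimension such that
$$\liminf_{n\to\infty}\hh(P_n\bmod B_1)/\hh(P_n)=0.$$
It exists because $A$ qualifies, and it is non-zero. Pass to a subsequence on which the ratio tends to $0$. Choose $A_1\subset A$ such that the sum map $B_1\times A_1\to A$ is an isogeny. The group $B_1(K)+A_1(K)$ has finite index in $A(K)$. On a further subsequence we thus have $P_n=P^*+x_{1,n}+Q_n$ with $x_{1,n}\in B_1(K)$ and $Q_n\in A_1(K)$.

Both sequences are generic. Since $A_1\to A/B_1$ is an isogeny, $\hh(Q_n)=o(\hh(P_n))$, and so $\hh(x_{1,n})\asymp\hh(P_n)$. If some $H\subsetneq B_1$ violated the purity of $(x_{1,n})$, then $\liminf\hh(P_n\bmod H)/\hh(P_n)=0$, contrary to the choice of $B_1$. If $A_1\neq0$, we finish by applying induction on the dimension to $(Q_n)$.
\end{proof}

The next proposition says that a pure sequence avoids hypersurfaces of bounded degree and relatively small height. It is an abelian counterpart of results on unit equations with coefficients of small height, such as those in \cite[Section~2]{KMN19}. Height bounds of this type for families of subvarieties are studied by von Buhren \cite{vB15}. We give a direct deduction from Theorem~\ref{thm:Vojta}.

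\begin{proposition}\label{prop:avoid}
Let $(x_n)$ be pure in $B(K)$, let $L$ be an ample line bundle on $B$, and let $\theta_0,\ldots,\theta_N$ be a basis of $H^0(B,L)$. There is $\eta_0>0$ such that, for all large $n$, we have $\sum_lc_l\theta_l(x_n)\neq0$ for every $c\in\bP^N(\Qbar)$ with $h(c)\leq\eta_0\hh(x_n)$.
\end{proposition}
\begin{proof}
Suppose not. After passing to a subsequence and renumbering the basis, we have
$$\theta_0(x_n)+\sum_{l=1}^Nc_{n,l}\theta_l(x_n)=0,\qquad h(1:c_{n,1}:\cdots:c_{n,N})=o(\hh(x_n)).$$
Fix an elliptic curve $E$ in Weierstrass form, and choose $Q_n\in E^N(\Qbar)$ whose components have $x$-coordinates $c_{n,1},\ldots,c_{n,N}$. Then $|Q_n|=o(|x_n|)$. On a further subsequence, the points $(x_n,Q_n)$ are generic in an irreducible closed subvariety $X$ of $B\times E^N$. Let $H$ be the identity component of the stabilizer of $X$.

The equation $\theta_0(P)+\sum_lx(Q^{(l)})\theta_l(P)=0$ holds at every point $(P,Q^{(1)},\ldots,Q^{(N)})$ of $X$ with all $Q^{(l)}\neq O$. If $H$ contained $B\times0$, then $\theta_0+\sum_lc_{n,l}\theta_l$ would vanish on all of $B$, which is impossible. Hence the homomorphism $B\to(B\times E^N)/H$ is non-zero. By purity, the image $\bar x_n$ of $x_n$ satisfies $|\bar x_n|\asymp|x_n|$.

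The images $y_n$ of $(x_n,Q_n)$ therefore satisfy $|y_n-\bar x_n|=o(|\bar x_n|)$ and $|y_n|\to\infty$. The $\bar x_n$ lie in a finitely generated group, so we may assume that the unit vectors $y_n/|y_n|$ converge. The sequence $(y_n)$ is generic in $Y=X/H$, which has positive dimension and finite stabilizer. Thus $y_n\notin Z_Y$ for large $n$. A sufficiently sparse choice of $\dim Y+1$ terms contradicts Theorem~\ref{thm:Vojta}.
\end{proof}

From now on, symmetric line bundles on abelian varieties are rigidified at the origin and carry their canonical metrics \cite[Section~9.5]{BG06}. These metrics are compatible with tensor products, with pullback by homomorphisms, and with rigidified isomorphisms. The associated height is the N\'eron-Tate height. For a section $\sigma$ over $K$, let $\|\sigma\|_v$ be its supremum norm over the $\C_v$-points, and put $\|\sigma\|_\infty=\max_{v\mid\infty}\|\sigma\|_v$. We call $\sigma$ \emph{integral} if $\|\sigma\|_v\leq1$ for every finite $v$. Every section becomes integral after multiplication by a suitable positive integer. Moreover,
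\begin{equation}\label{eq:lower}
\|\sigma\|_\infty\geq1\quad\text{for every integral }\sigma\neq0.
\end{equation}
Indeed, $\sigma$ is non-zero at some torsion point, and that point has height $0$.

\begin{definition}
A \emph{moving section} $(B,L,x_n,\varphi_n)$ consists of a very ample symmetric line bundle $L$ on an abelian variety $B$, a pure sequence $(x_n)$ in $B(K)$, and integral sections $\varphi_n$ of $L$ with $\varphi_n(x_n)\neq0$ and $\log\|\varphi_n\|_\infty=o(\hh(x_n))$. Here $\hh$ is the height attached to $L$. For finite $v$ and large $n$, put
$$\mu_n(v)=\frac{-w_v\log\|\varphi_n(x_n)\|_v}{\hh(x_n)}\geq0.$$
\end{definition}

\begin{proposition}\label{prop:key}
Let $(B,L,x_n,\varphi_n)$ and $(B',L',x'_n,\varphi'_n)$ be moving sections satisfying one of the following:
\begin{itemize}
\item[(I)] $(B,L,x_n)=(B',L',x_n')$, and $\dv\varphi_n$ and $\dv\varphi_n'$ have no common component;
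\item[(II)] $\hh(x'_n)=o(\hh(x_n))$.
\end{itemize}
If the $S_n$ are pairwise disjoint finite sets of finite places, then
$$\liminf_{n\to\infty}\sum_{v\in S_n}\min\{\mu_n(v),\mu_n'(v)\}=0.$$
\end{proposition}

\begin{proof}
Assume that the sum is at least $\gamma>0$ for all large $n$. By passing to a subsequence, we may assume that $x_n/|x_n|$ and $x_n'/|x_n'|$ converge in $B(K)\otimes\R$ and $B'(K)\otimes\R$.

\textbf{Step 1:} we fix local data and choose the parameters.

Choose a basis $\theta_0,\theta_1,\ldots$ of $H^0(B,L)$ consisting of integral sections, such that $\theta_0,\ldots,\theta_{\dim B}$ have no common zero. The latter define a finite morphism $\pi:B\to\bP^{\dim B}$. Choose a system $z$ of local parameters over $K$ at the origin. By translation it gives local parameters at every point. There are numbers $C_v\geq1$, equal to $1$ outside a finite set $S$ containing the infinite places, such that:
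\begin{itemize}
\item[(L1)] $\|\theta_l\|_v\leq C_v$ for all $l$, and $\max_{l\leq\dim B}\|\theta_l(x)\|_v\geq C_v^{-1}$ for all $x\in B(\C_v)$;
\item[(L2)] $z$ is an analytic isomorphism from a neighborhood $\Omega_v$ of $0$ in $B(\C_v)$ onto the open polydisk of radius $C_v^{-1}$;
\item[(L3)] for every $y\in B(K)$, some $\theta_l$ has norm at least $C_v^{-1}$ throughout $y+\Omega_v$.
\end{itemize}
For all but finitely many $v$, these follow by spreading out to an abelian scheme and taking $\Omega_v$ to be the kernel of reduction. At the remaining places, they follow from the boundedness of the metric, the inverse function theorem, and the compactness of $B(K_v)$. We make the same choices for $B'$, and we enlarge $S$ and the $C_v$ so that they serve for both.

Put $g=\max\{\dim B,\dim B'\}$. Fix a perfect square $m\geq4$ so large that
\begin{equation}\label{eq:choice of m}
\frac{m\gamma}{4}>4p+1,\qquad\text{where }p=4g\sqrt m.
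\end{equation}
In case (I), let $I=\{1,\ldots,m\}$ and write $i'=i$. In case (II), let $I$ be the ordered set $1'<1<2'<2<\cdots<m'<m$. We call $\{1,\ldots,m\}$ and $\{1',\ldots,m'\}$ the \emph{blocks}, so there is one block in case (I) and there are two in case (II). For $k\in I$, let $k^*$ be the first element of its block. Let $(B_k,L_k,\pi_k)$ be $(B,L,\pi)$ for $k=i$ and $(B',L',\pi')$ for $k=i'$. Put
$$X=\prod_{k\in I}B_k,\qquad\Delta=\prod_{k\in I}\deg\pi_k,\qquad c=2pm+1.$$
Let $c_0$ be the constant of Theorem~\ref{thm:product} for $\prod_k\bP^{\dim B_k}$ and $\epsilon_0=1/(2c\Delta)$. Let $\eta_0$ be a constant for which Proposition~\ref{prop:avoid} holds for all powers of $L$ and $L'$ with exponent between $1$ and $c_0$, with some fixed bases.

\emph{For the rest of this proof, implied constants depend only on the data chosen so far.} Let $\eta>0$ be small in terms of these data. Choose large, widely spaced indices $n_1<\cdots<n_m$, and define $y\in X(K)$ by $y_i=x_{n_i}$ and $y_{i'}=x'_{n_i}$. We can arrange the following:
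\begin{itemize}
\item[(a)] $S_{n_i}\cap S=\emptyset$, the conclusion of Proposition~\ref{prop:avoid} holds at each $y_k$, and $\pi_k$ is \'etale at $y_k$;
\item[(b)] $1+\log\|\varphi_{n_i}\|_\infty\leq\eta\hh(y_i)$ and $1+\log\|\varphi'_{n_i}\|_\infty\leq\eta\hh(y_{i'})$;
\item[(c)] the distance between $y_k/|y_k|$ and $y_{k^*}/|y_{k^*}|$ is less than $(2m)^{-1/2}$;
\item[(d)] $\hh(y_l)\geq2c_0\hh(y_k)$ whenever $k<l$ in $I$.
\end{itemize}
In case (II), condition (d) uses both $\hh(x_n')=o(\hh(x_n))$ and $\hh(x_n')\to\infty$.

Put $e_k=\lfloor R/|y_k|\rfloor$. By (c), we can take $R$ so large that
\begin{equation}\label{eq:choice of R}
\frac{R^2}{2}\leq e_k^2\hh(y_k)\leq R^2,\qquad\hh(e_ky_k-e_{k^*}y_{k^*})\leq\frac{R^2}{2m},\qquad\sum_k\hh(y_k)\leq R^2.
\end{equation}
Then $e_k^2\geq c_0e_l^2$ for $k<l$. Finally, let $d$ be an integer that is large in terms of all the previous choices, and put $\Theta=\eta dR^2$. From (b), \eqref{eq:lower}, and \eqref{eq:choice of R} we get
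\begin{equation}\label{eq:Theta}
d\leq de_k^2\leq\Theta,\qquad de_i^2\log\|\varphi_{n_i}\|_\infty\leq\Theta,\qquad de_{i'}^2\log\|\varphi'_{n_i}\|_\infty\leq\Theta.
\end{equation}

\textbf{Step 2:} we define a line bundle on $X$ for which $y$ has small height.

By a linear form we mean $\ell=\sum a_kt_k$ with $a_k\in\Z$, involving only the variables $t_k$ of one block. It defines a homomorphism $\sum a_k\pr_k$ from $X$ to $B$ or $B'$. Let $\cL(\ell^2)$ be the pullback of $L$ or $L'$ under it. By the theorem of the cube and the symmetry of $L$ and $L'$, the bundle $\bigotimes_\nu\cL(\ell_\nu^2)$ depends only on the quadratic form $q=\sum_\nu\ell_\nu^2$, up to a unique rigidified isomorphism. This isomorphism is an isometry, and we denote the bundle by $\cL(q)$.

Given an expression of $q$ as a sum of $M$ squares, a \emph{monomial} is a section of $\cL(q)$ obtained by multiplying pullbacks of basis sections, one for each square. Monomials are integral, and their $v$-norms are at most $C_v^M$.

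Put $u_k=e_kt_k$ and
$$q_0=\sum_kt_k^2,\qquad q_1=\sum_{k=k^*}u_k^2+\sum_{k\neq k^*}(u_k-u_{k^*})^2,\qquad Q=q_0+pq_1.$$
By \eqref{eq:choice of R},
\begin{equation}\label{eq:upper}
\hh_{\cL(dQ)}(y)\leq d(R^2+3pR^2)\leq4pdR^2.
\end{equation}
For $k\neq k^*$ we have
\begin{align*}
2u_{k^*}^2+2(u_k-u_{k^*})^2-u_k^2&=(u_k-2u_{k^*})^2,\\
2u_k^2+2u_{k^*}^2-(u_k-u_{k^*})^2&=(u_k+u_{k^*})^2.
\end{align*}

The first identity shows that $2q_1-u_k^2$ is a sum of $O(1)$ squares, and this is clear for $k=k^*$ too. Hence $Q-u_k^2$ is $q_0$ plus a sum of $O(1)$ squares. Because of the summand $q_0$, its monomials define a closed immersion of $X$ into a projective space. As $d$ is large, products of $d$ of them span $H^0(X,\cL(d(Q-u_k^2)))$. Thus this space is spanned by integral sections $\alpha$ with $\log\|\alpha\|_\infty=O(\Theta)$.

The second identity shows that $2m\sum_ku_k^2-q_1$ is a sum of $O(1)$ squares. Also $\sum_ku_k^2-q_0=\sum_k(e_k^2-1)t_k^2$. So $d(c\sum_ku_k^2-Q)$ is a sum of $M=O(\Theta)$ squares. By (L1), for each $v$ this form has a monomial $\tau_v$ with
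\begin{equation}\label{eq:tau}
C_v^{-M}\leq\|\tau_v(y)\|_v\leq\|\tau_v\|_v\leq C_v^M.
\end{equation}
Multiplication by $\tau_v$ sends sections of $\cL(dQ)$ to sections of $\bigotimes_k\pr_k^*L_k^{\otimes d_k}$, where $d_k=cde_k^2=O(\Theta)$.

\textbf{Step 3:} we construct the auxiliary section.

For $1\leq i\leq m$, put
$$\psi_i=(\pr_i^*\varphi_{n_i})^{de_i^2},\qquad\psi_i'=(\pr_{i'}^*\varphi'_{n_i})^{de_{i'}^2}.$$
These are sections of $\cL(du_i^2)$ and $\cL(du_{i'}^2)$. Let $V=H^0(X,\cL(dQ))$, and let $V_i,V_i'\subseteq V$ consist of the sections divisible by $\psi_i$ and by $\psi_i'$, respectively. In both cases (I) and (II), the divisors of $\psi_i$ and $\psi_i'$ have no common component. So $V_i\cap V_i'$ consists of the sections divisible by $\psi_i\psi_i'$.

For positive definite $q$, the bundle $\cL(q)$ is ample. Its Hermitian form is, block by block, the tensor product of $q$ with the Hermitian form of $L$ or $L'$. The Riemann-Roch theorem \cite[Section~16]{Mum70} gives
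$$h^0(\cL(q))=h^0(\cL(q_0))\prod_{k=k^*}\det(q|_{\text{block of }k})^{\dim B_k}.$$
Let $\kappa_k$ be the maximum of $u_k^2/Q$ on non-zero real vectors. Since $u_k^2\leq2q_1$, we have $\kappa_k\leq2/p\leq1/4$. As $u_k^2$ has rank one, subtracting $ju_k^2$ from $Q$ multiplies the determinant of the block of $k$ by $1-j\kappa_k$. Hence the codimension of $V_i+V_i'$, divided by $\dim V$, equals
$$1-2(1-\kappa_i)^g+(1-2\kappa_i)^g\leq\bigl(1-(1-\kappa_i)^g\bigr)^2$$
in case (I), and equals
$$\bigl(1-(1-\kappa_i)^{\dim B}\bigr)\bigl(1-(1-\kappa_{i'})^{\dim B'}\bigr)$$
in case (II). Either way it is at most $4g^2/p^2=1/(4m)$. Writing $\rho=\dim_\Q V$ and $\rho_i=\dim_\Q(V_i+V_i')$, we obtain
\begin{equation}\label{eq:dimension}
\rho_1+\cdots+\rho_m\geq(m-\tfrac12)\rho.
\end{equation}

Let $\Lambda_i\subseteq V$ be the group of sections $\psi_i\alpha+\psi_i'\alpha'$ with $\alpha,\alpha'$ integral. By Step~2 and \eqref{eq:Theta}, and after multiplying by an integral basis of $K$, we find $\rho_i$ elements of $\Lambda_i$ that are linearly independent over $\Q$ and satisfy $\|\cdot\|_\infty\leq W$, where $W\geq1$ and $\log W=O(\Theta)$. Note that $\|\cdot\|_\infty$ extends to a norm on $V\otimes_\Q\R$. By \eqref{eq:lower} and a comparison of volumes, the ball of radius $r\geq1$ contains at most $(3r)^\rho$ integral sections.

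Let $J$ be the least integer exceeding $(6\rho W)^{2m}$. Consider the tuples $(\sigma_1,\ldots,\sigma_m)$ in which $\sigma_i$ is a combination of the chosen elements of $\Lambda_i$ with coefficients in $\{1,\ldots,J\}$. By \eqref{eq:dimension} there are at least $J^{(m-1/2)\rho}$ of them. The vector $(\sigma_i-\sigma_1)_{i\geq2}$ takes at most $(6\rho JW)^{(m-1)\rho}$ values, which is fewer. So two of the tuples differ by $(\sigma,\ldots,\sigma)$ with $\sigma\neq0$. Since $\rho$ grows polynomially in $d$, we have $\log\rho\leq d\leq\Theta$. Therefore
\begin{equation}\label{eq:sigma}
0\neq\sigma\in\Lambda_1\cap\cdots\cap\Lambda_m,\qquad\log\|\sigma\|_\infty\leq\log(\rho JW)=O(\Theta).
\end{equation}

\textbf{Step 4:} the index of $\sigma$ at $y$ with respect to $(de_k^2)$ is less than $1/2$.

Suppose otherwise. Let $\omega=\sigma\tau$, where $\tau$ is any one of the $\tau_v$. The morphism $\Pi=\prod_k\pi_k$ is finite and flat of degree $\Delta$, and $\omega$ is a section of $\Pi^*\mathcal O((d_k)_k)$. Its norm is a multihomogeneous polynomial $F\neq0$ of degrees $\Delta d_k$. The section $\omega$ divides $\Pi^*F$, and each $\pi_k$ is \'etale at $y_k$. So $F$ has index at least $1/(2c\Delta)=\epsilon_0$ at $\Pi(y)$ with respect to its degrees.

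At each place, the coefficients of $F$ are bounded by its supremum on the unit polydisk. The value of a norm is a product over a fiber. By (L1), that supremum is therefore at most $(\|\omega\|_vC_v^{\sum d_k})^\Delta$. Since $\omega$ is integral and $\log\|\omega\|_\infty=O(\Theta)$, we get $h(F)=O(\Theta)$.

Theorem~\ref{thm:product} now gives $k\in I$ and a form $G\neq0$ of degree at most $c_0$ that vanishes at $\pi_k(y_k)$ and satisfies
$$h(G)=O\bigl(\Theta/(de_k^2)\bigr)=O(\eta\hh(y_k)).$$
Then $\pi_k^*G$ is a non-zero section of $L_k^{\otimes\deg G}$ vanishing at $y_k$. Its coordinate vector in the fixed basis has height at most $h(G)+O(1)$, which is $O(\eta\hh(y_k))$ by (b). For small $\eta$ this is at most $\eta_0\hh(y_k)$, contrary to (a).

\textbf{Step 5:} we bound the height of $y$ from below.

Expand $\sigma$ at $y$ in the translated parameters $z_k$. Let $z^{\bfj}=\prod_kz_k^{j_k}$ be a monomial that occurs and realizes the index. By Step~4, $|j_k|\leq de_k^2/2$ for every $k$. For a local generator $\xi$ of $\cL(dQ)$ at $y$, put
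$$\partial\sigma=(\text{coefficient of }z^{\bfj}\text{ in }\sigma/\xi)\cdot\xi(y).$$
No proper divisor of the monomial $z^{\bfj}$ occurs in $\sigma/\xi$. Hence $\partial\sigma$ is independent of $\xi$, and $\partial(\sigma\tau_v)=\partial\sigma\cdot\tau_v(y)$. As $\partial\sigma$ is a non-zero $K$-rational vector in the fiber at $y$,
\begin{equation}\label{eq:product formula}
\hh_{\cL(dQ)}(y)=-\sum_vw_v\log\|\partial\sigma\|_v.
\end{equation}

Fix $v$, and trivialize each $L_k$ on $y_k+\Omega_v$ by the section given in (L3). Cauchy's inequality and (L1)--(L3) give
$$\|\partial(\sigma\tau_v)\|_v\leq\|\sigma\|_v\|\tau_v\|_v\,C_v^{2\sum d_k+\sum|j_k|}.$$
With \eqref{eq:tau} and \eqref{eq:sigma}, this shows that $\log\|\partial\sigma\|_v\leq O(\Theta)$ for $v\in S$ and $\log\|\partial\sigma\|_v\leq0$ for $v\notin S$.

Now let $v\in S_{n_i}$, so that $C_v=1$. Write
$$\sigma\tau_v=\psi_i\cdot\alpha\tau_v+\psi_i'\cdot\alpha'\tau_v$$
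with $\alpha,\alpha'$ integral. Each of $\alpha\tau_v$, $\alpha'\tau_v$, $\pr_i^*\varphi_{n_i}$, and $\pr_{i'}^*\varphi_{n_i}'$ is a section of a product of powers of the $\pr_k^*L_k$ and has $v$-norm at most $1$. By Cauchy's inequality, their power series in our trivializations have $v$-integral coefficients. The series of $\varphi_{n_i}$ involves only $z_i$, and its constant term has absolute value $\|\varphi_{n_i}(y_i)\|_v$. So every coefficient of $\psi_i$ in degree at most $de_i^2/2$ has absolute value at most $\|\varphi_{n_i}(y_i)\|_v^{de_i^2/2}$. The same reasoning applies to $\psi_i'$, and hence
$$\|\partial\sigma\|_v\leq\max\Bigl\{\|\varphi_{n_i}(y_i)\|_v^{de_i^2/2},\ \|\varphi'_{n_i}(y_{i'})\|_v^{de_{i'}^2/2}\Bigr\}.$$
By \eqref{eq:choice of R},
$$-w_v\log\|\partial\sigma\|_v\geq\frac{dR^2}{4}\min\{\mu_{n_i}(v),\mu_{n_i}'(v)\}.$$

The sets $S_{n_i}$ are disjoint. Summing in \eqref{eq:product formula} and comparing with \eqref{eq:upper}, we find
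$$4pdR^2\geq\frac{m\gamma}{4}dR^2-O(\eta dR^2).$$
For small $\eta$ this contradicts \eqref{eq:choice of m}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extending $K$ changes neither side of \eqref{eq:main} at a given point. So we may assume that all abelian subvarieties of $A$ are defined over $K$. Suppose that the theorem is false. Then \eqref{eq:main} fails along a generic sequence $(P_n)$, with weights depending on $n$. For non-negative $\lambda,\lambda'$ and positive $h_1,h_2$, we have
$$\min\{a\lambda,b\lambda'\}\leq\max\{ah_1,bh_2\}\min\{\lambda/h_1,\lambda'/h_2\}.$$
Consequently
$$\sum_v\nu_n(v)>\epsilon,\qquad\text{where }\nu_n(v)=\min\left\{\frac{\lambda_{D,v}(P_n)}{h_D(P_n)},\frac{\lambda_{D',v}(P_n)}{h_{D'}(P_n)}\right\}.$$
For fixed $n$, only finitely many $\nu_n(v)$ are non-zero. For fixed $v$, Lemma~\ref{lem:stabilizer} gives $\nu_n(v)\to0$. After passing to a subsequence, we thus have pairwise disjoint finite sets $S_n$ of finite places with
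\begin{equation}\label{eq:mass}
\sum_{v\in S_n}\nu_n(v)\geq\epsilon/2.
\end{equation}

Apply Lemma~\ref{lem:scales}, and pull back the divisors and their Weil functions by the finite \'etale map $P^*+\phi$. We may then assume that $A=B_1\times\cdots\times B_r$ and $P_n=(x_{1,n},\ldots,x_{r,n})$. This sequence is still generic.

Let $H$ be the identity component of the stabilizer of $D$, and let $j$ be the least index with $B_j\not\subseteq H$. Put
$$B=B_j,\qquad x_n=x_{j,n},\qquad Y=\prod_{i>j}B_i,\qquad b_n=(x_{i,n})_{i>j}.$$
Then $D$ is the pullback of a divisor on $B\times Y$, which we also call $D$, and $\hh(b_n)=o(\hh(x_n))$. By purity, the image of $x_n$ in $A/H$ has height $\asymp\hh(x_n)$. Lemma~\ref{lem:stabilizer} yields
\begin{equation}\label{eq:comparable}
h_D(P_n)\asymp\hh(x_n).
\end{equation}

Choose very ample symmetric bundles $L$ on $B$ and $L_Y$ on $Y$ such that $(L\boxtimes L_Y)(-D)$ is globally generated. Let $\Phi\neq0$ be a section of $L\boxtimes L_Y$ with $\dv\Phi\geq D$. Write $\Phi=\sum_l\theta_l\otimes\beta_l$, where the $\theta_l$ are integral and form a basis of $H^0(B,L)$. Let $\beta$ be one of the non-zero $\beta_l$. After scaling $\Phi$, we may assume that $\beta$ is integral.

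For large $n$, genericity gives $\beta(b_n)\neq0$ and $\Phi(x_n,b_n)\neq0$. The numbers $\beta_l(b_n)/\beta(b_n)\in K$ have height $O(\hh(b_n)+1)$. So they have a common denominator $k_n\in\Z_{>0}$ with $\log k_n=o(\hh(x_n))$, and
$$\varphi_n=k_n\sum_l\frac{\beta_l(b_n)}{\beta(b_n)}\theta_l$$
defines a moving section $(B,L,x_n,\varphi_n)$. At every finite place,
$$\|\varphi_n(x_n)\|_v\|\beta(b_n)\|_v\leq\|\Phi(x_n,b_n)\|_v.$$
Since $\dv\Phi\geq D$, for all $v$ outside a fixed finite set we obtain
\begin{equation}\label{eq:transfer}
\frac{\lambda_{D,v}(P_n)}{\hh(x_n)}\leq\mu_n(v)+\delta_n(v),\qquad\text{where }\delta_n(v)=\frac{-w_v\log\|\beta(b_n)\|_v}{\hh(x_n)}\geq0.
\end{equation}
The sum of $\delta_n(v)$ over the finite places is $O((\hh(b_n)+1)/\hh(x_n))=o(1)$.

The same construction for $D'$ gives an index $j'$ and a moving section $(B',L',x_n',\varphi_n')$. By symmetry, assume $j\leq j'$. If $j<j'$, condition (II) of Proposition~\ref{prop:key} holds.

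If $j=j'$, we use the same $L$ and $L_Y$ for both divisors. Since $D$ and $D'$ have no common component, global generation lets us choose $\Phi$ and $\Phi'$ so that their divisors have no common component. Their common zero locus then has codimension at least $2$ in $B\times Y$. As $(b_n)$ is generic, its fiber over $b_n$ is empty or has codimension at least $2$ in $B$ for large $n$. So condition (I) holds.

The sets $S_n$ eventually avoid any fixed finite set of places. Hence \eqref{eq:mass}, together with \eqref{eq:comparable} and \eqref{eq:transfer} for both divisors, gives
$$\liminf_{n\to\infty}\sum_{v\in S_n}\min\{\mu_n(v),\mu_n'(v)\}>0.$$
This contradicts Proposition~\ref{prop:key}.
\end{proof}

Theorem~\ref{thm:main} implies that there is almost no cancellation between Weil functions of distinct prime divisors.

\begin{corollary}\label{cor:no cancellation}
Let $Y_1,\ldots,Y_r$ be distinct prime divisors on $A$, let $S$ be a finite set of places, and let $\epsilon>0$. For every $P\in A(K)$ outside a proper closed subset, the numbers $h_{Y_i}(P)$ are positive and
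$$\sum_{v\notin S}\Bigl|\sum_{i=1}^ra_i\lambda_{Y_i,v}(P)\Bigr|\geq(1-\epsilon)\sum_{i=1}^r|a_i|h_{Y_i}(P)\qquad\text{for all }\bfa\in\R^r.$$
\end{corollary}
\begin{proof}
For non-negative numbers $\lambda_i$, we have
$$\Bigl|\sum_ia_i\lambda_i\Bigr|\geq\sum_i|a_i|\lambda_i-2\sum_{a_i>0>a_j}\min\{|a_i|\lambda_i,|a_j|\lambda_j\}.$$
Take $\lambda_i=\lambda_{Y_i,v}(P)$ and sum over $v\notin S$. By Lemma~\ref{lem:stabilizer}, outside a proper closed subset we have $h_{Y_i}(P)>0$ and $\sum_{v\in S}\lambda_{Y_i,v}(P)\leq\frac\epsilon2h_{Y_i}(P)$ for every $i$. To bound the sums of minima, apply Theorem~\ref{thm:main} to each pair $(Y_i,Y_j)$ with $\epsilon/(4r^2)$ in place of $\epsilon$.
\end{proof}

\begin{corollary}\label{cor:cosets}
Let $D_1,\ldots,D_s$ be arbitrary divisors on $A$ with chosen Weil functions, let $U$ be the complement of their supports, and let $S$ be a finite set of places. There is a finite set $\cT$ of cosets such that every $P\in U(K)$ lies on some $T\in\cT$ with the following property: for all $\bfa\in\Z^s$,
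$$\sum_ia_i\lambda_{D_i,v}(P)=0\ \text{ for all }v\notin S\quad\Longrightarrow\quad\sum_ia_iD_i|_T=0.$$
The last equality is an equality of divisors on $T$.
\end{corollary}
\begin{proof}
We use induction on $\dim A$. There is nothing to prove if all $D_i$ are zero, and in particular if $\dim A=0$. Write $D_i=\sum_jm_{ij}Y_j$ with distinct prime divisors $Y_j$. Enlarging $S$ only strengthens the assertion, so we may assume that $\lambda_{D_i,v}=\sum_jm_{ij}\lambda_{Y_j,v}$ for $v\notin S$. By Corollary~\ref{cor:no cancellation} with $\epsilon=1/2$, the coset $T=A$ works for all $P$ outside a closed set $Z\subsetneq A$.

By Theorem~\ref{thm:Faltings}(i), $Z(K)$ is covered by finitely many cosets of smaller dimension. Discard those that do not meet $U$. Each remaining coset is isomorphic over $K$ to an abelian variety. We apply the induction hypothesis to the restrictions of the $D_i$ and of their Weil functions.
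\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
Choose $S$ such that $\Gamma$ consists of $S$-units. Apply Corollary~\ref{cor:cosets} with $D_i=\dv f_i$ and $\lambda_{D_i,v}=-w_v\log|f_i|_v$. Let $T$ be the coset attached to $P$. If $\bfa\in\Rel(P)$, then $f^{\bfa}|_T$ has divisor zero. It is therefore constant, with value $f^{\bfa}(P)\in\Gamma$. Thus $\Rel(P)\subseteq\Rel(T)$, and the opposite inclusion is clear. Assertions (i) and (ii) follow at once.
\end{proof}

\section{Further applications}\label{sec:further}

We now turn to the setting of \cite{BBHOS25}. All elliptic curves in this section are given by Weierstrass equations over $\Z$, and $d_P$ is as in Example~\ref{eg:denominator}. A tuple of non-zero rational numbers is \emph{minimally dependent} if it is multiplicatively dependent but none of its proper subtuples is. Every dependent tuple contains a minimally dependent one.

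\begin{theorem}\label{thm:minimal}
Let $E_1,\ldots,E_s$ be elliptic curves over $\Q$. For each $i$, let $F_i$ be either the map $P\mapsto d_P$ or a non-constant function in $\Q(E_i)$. Let $\mathcal M$ be the set of $(P_1,\ldots,P_s)\in\prod_iE_i(\Q)$ for which the $F_i(P_i)$ are defined, non-zero, and minimally dependent.
\begin{itemize}
\item[(i)] The set $\mathcal M$ lies in finitely many cosets of dimension at most $s/2$.
\item[(ii)] There is a constant $C$ such that, for every $N\geq1$ and all sets $\Sigma_i\subseteq E_i(\Q)$ with at most $N$ elements,
$$\#\bigl(\mathcal M\cap(\Sigma_1\times\cdots\times\Sigma_s)\bigr)\leq CN^{\lfloor s/2\rfloor}.$$
\item[(iii)] If the $E_i$ are pairwise non-isogenous over $\Q$, then $\mathcal M$ is finite.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\Delta_i$ be the non-zero divisor $(O)$ or $\dv F_i$, according to the type of $F_i$. It has a Weil function equal to $-\log|F_i|_p$ at every prime $p$. Apply Corollary~\ref{cor:cosets} to $A=\prod_iE_i$, $D_i=\pr_i^*\Delta_i$, and $S=\{\infty\}$. A point of $\mathcal M$ satisfies a relation in which every exponent $a_i$ is non-zero. So it lies on some $T\in\cT$ with
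\begin{equation}\label{eq:divisor relation}
\sum_ia_i\,(\pr_i^*\Delta_i)|_T=0.
\end{equation}

Let $T$ be a translate of $B$, and let $I$ be the set of $i$ with $\pr_i|_B\neq0$. The terms of \eqref{eq:divisor relation} with $i\notin I$ vanish. For $i\in I$, let $H_i$ be the identity component of the kernel of $\pr_i|_B$; it has codimension one in $B$. The $i$-th term of \eqref{eq:divisor relation} is a non-zero combination of translates of $H_i$. It can cancel only if $H_i=H_j$ for some other $j\in I$.

Hence there are at most $s/2$ distinct subgroups $H_i$. Their intersection in $B$ is trivial, so $\dim B\leq s/2$. This proves (i). If $H_i=H_j$, then $E_i$ and $E_j$ are both isogenous to $B/H_i$. Under the hypothesis of (iii), this forces $I=\emptyset$ and $B=0$. Finally, a coset of dimension $e$ has a finite projection onto a product of $e$ of the curves. It therefore contains $O(N^e)$ points of $\prod_i\Sigma_i$, which proves (ii).
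\end{proof}

\begin{remark}
Part (ii) applies both to the points $n_iP_i+Q_i$ with the $n_i$ in an interval and to points of bounded height. These are the two situations considered in \cite{BBHOS25}.

The exponent is best possible for $s=2k\geq4$. Take distinct primes $\ell_1,\ldots,\ell_{k-1}>3$, and put $c_i=3\ell_i^{4(k-1)}$ for $i<k$ and $c_k=3(\ell_1\cdots\ell_{k-1})^4$. These numbers are minimally dependent. Each curve $y^2=x^3+c_ix$ is isomorphic over $\Q$ to $y^2=x^3+3x$, on which $(1,2)$ has infinite order, and satisfies $x(P)\,x(P+(0,0))=c_i$. With $P_i$ on the $i$-th curve, the $2k$ numbers $x(P_i)$ and $x(P_i+(0,0))$ are therefore dependent. By Theorem~\ref{thm:relations}(ii), applied to each proper subtuple with $\Gamma=\{1\}$, they are minimally dependent unless $(P_1,\ldots,P_k)$ lies on one of finitely many proper cosets.
\end{remark}

For a single curve, we can say when the identity \eqref{eq:divisor relation} is possible.

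\begin{theorem}\label{thm:one curve}
Let $E$ be an elliptic curve over $\Q$ and let $s\geq1$. There is a finite set $\Sigma\subseteq E(\Q)$ with the following property. Let $P_1,\ldots,P_s\in E(\Q)\setminus\Sigma$ be such that $P_i+P_j$ and $P_i-P_j$ have infinite order for all $i\neq j$. Then $d_{P_1},\ldots,d_{P_s}$ are multiplicatively independent, and so are $x(P_1),\ldots,x(P_s)$.
\end{theorem}
\begin{proof}
We treat the two assertions together. Let $\Delta$ be either $(O)$ or $\dv x=(R_0)+(-R_0)-2(O)$, where $R_0\neq O$. Let $\cT$ be given by Corollary~\ref{cor:cosets} for the divisors $\pr_i^*\Delta$ on $E^s$, as in the previous proof. Let $\Sigma$ contain the rational points in the support of $\Delta$ and the value of every coordinate that is constant on some $T\in\cT$.

Suppose that $P=(P_1,\ldots,P_s)$ is as in the statement and satisfies a relation $\bfa\neq0$. Then \eqref{eq:divisor relation} holds on a coset $T=P+B$ on which no coordinate is constant. Since $\operatorname{End}_\Q(E)=\Z$, the variety $B$ is the image of a power of $E$ under an integer matrix, and this matrix has no zero row. So there are non-zero integers $k_i$ such that the map $R\mapsto(P_i+k_iR)_i$ sends $E$ into $T$.

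Regard $\Delta$ as a finitely supported function on $G=E(\Qbar)$. The maps $R\mapsto P_i+k_iR$ are \'etale, so pulling back \eqref{eq:divisor relation} gives
\begin{equation}\label{eq:function relation}
\sum_ia_i\Delta(P_i+k_iR)=0\qquad\text{for all }R\in G.
\end{equation}
As $\Delta$ is even, we may replace $(P_i,k_i)$ by $(-P_i,-k_i)$ and assume that all $k_i>0$. The $P_i$ remain distinct modulo torsion. Let $k$ be the least $k_i$ with $a_i\neq0$.

Write $G=G_{\mathrm{tors}}\oplus W$, where $W$ is a $\Q$-vector space and $G_{\mathrm{tors}}\cong(\Q/\Z)^2$. The two coordinate characters of $(\Q/\Z)^2$ are non-trivial on $E[n]$ for every $n>1$. Let $\chi_0$ be one of them, chosen with $\chi_0(R_0)\neq1$ if $R_0$ is torsion. Let $\chi:G\to\C^*$ be any character extending $\chi_0$.

Multiply \eqref{eq:function relation} by $\chi(kR)$ and sum over $R\in G$. If $k_i>k$, then $kE[k_i]=E[n]$ for some $n>1$. So $R\mapsto\chi(kR)$ is non-trivial on $E[k_i]$, and the $i$-th term contributes $0$. The terms with $k_i=k$ give
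$$k^2\Bigl(\sum_{R\in G}\Delta(R)\chi(R)\Bigr)\Bigl(\sum_{k_i=k}a_i\chi(-P_i)\Bigr)=0.$$

Each factor in parentheses is the value at $\chi|_W$ of an element of the group algebra $\C[W]$. The first factor is $1$ or $\chi(R_0)^{-1}(\chi(R_0)-1)^2$, so the first element is non-zero by the choice of $\chi_0$. The second element is non-zero because the $P_i$ are distinct modulo torsion. Since $W$ is torsion-free, $\C[W]$ is an integral domain, so the product of the two elements is non-zero. But a non-zero element of $\C[W]$ cannot vanish at every character of $W$. This contradiction proves the theorem.
\end{proof}

\begin{remark}
The hypothesis on $P_i\pm P_j$ cannot be dropped. We always have $d_{-P}=d_P$ and $x(-P)=x(P)$. On $y^2=x^3+3x$, with $R=(0,0)$, we also have $x(P)x(P+R)=x(Q)x(Q+R)$ for all $P,Q\notin\{O,R\}$.
\end{remark}

\end{document}
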